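\documentclass[10pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\renewcommand{\O}{\Omega}
\newcommand{\md}{{\rm d}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\one}{{\bf 1}}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{center}
{\LARGE\bf $W^{1,p}$-quasiconvexity does not imply\\[1mm] weak lower semicontinuity}\\
\vspace{3mm}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Ball and Murat showed in 1984 that $W^{1,p}$-quasiconvexity of $W$ is necessary for the sequential weak lower semicontinuity of $\int_\O W(\nabla u)\,\md x$ on $W^{1,p}(\O;\R^m)$. Whether it is also sufficient when $W$ is continuous has remained open. We show that the answer is negative for every finite $p$. Our integrands are real-valued, locally Lipschitz, coercive and of polynomial growth, and they satisfy the quasiconvexity inequality for all test maps in $W_0^{1,1}$. Semicontinuity can fail even within one Dirichlet class. It can also fail for energies that blow up as the determinant tends to zero. The construction ties one block of the gradient to a power of the inverse of another block. This forces singular lines to form, and such lines cannot end inside the domain at finite cost.
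\end{abstract}

\section{Introduction}
This paper concerns the direct method for vectorial variational problems whose integrands grow faster in some directions than in others. The model problem, which includes the equilibrium problem of nonlinear elasticity, is to
\begin{equation}\label{motivation}
\mbox{minimize }\ J(u):=\int_\O W(\nabla u(x))\,\md x\ ,
\end{equation}
where $\O\subset\R^n$ is open and bounded, $u\in W^{1,p}(\O;\R^m)$, and $W:\R^{m\times n}\to[0,+\infty]$ is continuous. The method requires $J$ to be sequentially weakly lower semicontinuous, and one would like to know which integrands have this property.

Suppose that for some $c,C>0$ and $1\le p\le q<+\infty$
\begin{equation}\label{growth}
c(-1+|A|^p)\le W(A)\le C(1+|A|^q)\ .
\end{equation}
If $q=p$, the answer is Morrey's quasiconvexity \cite{morrey,acerbi-fusco}. Stored energies in elasticity, however, have no matching upper and lower bounds. Polyconvexity \cite{ball77} handles many of them, but it is far from necessary. Ball and Murat \cite{ball-murat} therefore called $W$ \emph{$W^{1,p}$-quasiconvex} if
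\begin{equation}\label{qc}
|D|\,W(A)\le\int_D W(A+\nabla\psi(x))\,\md x
\end{equation}
for all $A\in\R^{m\times n}$, all bounded open $D\subset\R^n$ with $|\partial D|=0$, and all $\psi\in W_0^{1,p}(D;\R^m)$. The condition becomes stronger as $p$ decreases, and $p=+\infty$ gives Morrey's notion. They proved that it is \emph{necessary} for sequential weak lower semicontinuity on $W^{1,p}$, without any upper bound on $W$.

The question \emph{whether it is also sufficient for continuous $W$} goes back to their paper. It is recorded as open by Mandallena \cite{mandallena} and, for semicontinuity on Dirichlet classes, by Astala, Faraco, Guerra, Koski and Kristensen \cite{afgkk}. Without continuity there is an easy counterexample, the indicator function of two rank-one connected matrices \cite[Example~3.5]{ball-murat}. A different phenomenon, caused by a discontinuous dependence on $x$, is described in \cite{gangbo}. On the positive side, semicontinuity is known under an additional localization hypothesis \cite{mandallena}, and along sequences in $W^{1,q}$ if $q<pn/(n-1)$ \cite{fonseca-maly}. It also follows from closed $W^{1,p}$-quasiconvexity, which asks for Jensen's inequality for all homogeneous $W^{1,p}$-gradient Young measures \cite{pedregal,kristensen}.

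Our aim is to \emph{answer the question in the negative for every finite $p$}. We do so with real-valued integrands which satisfy \eqref{growth} and are even $W^{1,1}$-quasiconvex.

Our construction echoes two ideas of Bene\v{s}ov\'a, Kru\v{z}\'{\i}k and Path\'o \cite{bkp}. The first is to let the energy grow with the inverse of a matrix, so that singular matrices behave like points at infinity. The second is to repair a map on a small set so that its gradient becomes invertible, with a controlled inverse. We build a loose analogue of the first idea into a set of matrices $\cK\subset\R^{8\times3}$, the set of gradients of one periodic map. Two planar maps $w$ and $v$ can be read off from this map, and on the unbounded part of $\cK$ they satisfy
\begin{equation}\label{tie}
|\nabla v|\approx|(\nabla w)^{-1}|^{\gamma}
\end{equation}
with a small $\gamma>0$. There, $w$ is almost holomorphic and has a branch point. Branch points are stable, so \eqref{tie} suggests that every nearby map of low energy has a singular line.

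Since the integrand is finite, a competitor may violate \eqref{tie} cheaply on small sets where its gradient is moderate. A truncation resembling the second idea deals with this. We repair $v$ to a quasiconformal map, and Astala's theorem \cite{astala}, applied to the inverse, shows that these sets are too small to remove the singular line or to end it. Consequently, the periodic pattern is available to weakly converging sequences, but not to the test maps in \eqref{qc}.

Some further ingredients have known precursors. The bounded part of the pattern uses the three resonant waves of \v{S}ver\'ak \cite{sverak}. Using the torus of gradients of a smooth periodic map as a set without compactness is also his idea; see \cite{kms}. Weights that enforce a constraint only at large gradients are familiar from the Lavrentiev phenomenon \cite{ball-mizel}. The last step of our quasiconvexity proof is in the spirit of the transition layer estimates of Ball and James \cite{ball-james}.

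The rest of this section lists the known results that we need. The main theorems are stated in Section~\ref{mainresults}. Section~\ref{aux} describes $\cK$ and proves that singular lines form and persist. In Section~\ref{mains} we define the integrands and prove the theorems.

We write $|A|$ for the Euclidean norm of a matrix, $\|A\|$ for its operator norm, and $\fint$ for a mean value. Points of $\R^3$ are $x=(z,t)$ with $z=(x_1,x_2)\in\R^2\cong\C$, and $\partial,\bar\partial$ are the Wirtinger derivatives in $z$. Discs in the plane are denoted by $B_r(z_0)$, and we put $B_r:=B_r(0)$ and $Z_r:=B_r\times(-r,r)$. The positive constants $c$ and $C$ may differ between occurrences. In Section~\ref{aux} they depend only on $p$.

\subsection{Quasiconvex envelopes and quasiconformal maps}\label{known}
A real-valued continuous $W\ge0$ is $W^{1,s}$-quasiconvex if and only if
\begin{equation}\label{qc2}
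\int_{\R^n}\big(W(A+\nabla\psi)-W(A)\big)\,\md x\ge0
\end{equation}
for all $A$ and all compactly supported $\psi\in W^{1,s}(\R^n;\R^m)$. Locally bounded quasiconvex functions are locally Lipschitz.

Let $f$ be continuous with $-C\le f(A)\le C(1+|A|^s)$. Its quasiconvex envelope
$$Qf(A)=\inf\Big\{\int_{(0,1)^n}f(A+\nabla\psi)\,\md x;\ \psi\in W_0^{1,\infty}((0,1)^n;\R^m)\Big\}$$
is $W^{1,s}$-quasiconvex. By the relaxation theorem, for every bounded Lipschitz domain $\omega$ and every $u\in W^{1,s}(\omega;\R^m)$,
\begin{equation}\label{relax}
\inf\Big\{\int_\omega f(\nabla y)\,\md x;\ y\in u+W_0^{1,s}(\omega;\R^m)\Big\}\le\int_\omega Qf(\nabla u)\,\md x\ .
\end{equation}
All this can be found in \cite[Chapters~5, 6 and 9]{dacorogna}.

A planar map $G\in W^{1,2}_{\rm loc}$ with $\|\nabla G\|^2\le K\det\nabla G$ a.e.\ has a continuous representative. It is called $K$-quasiconformal if it is also injective. In that case $G^{-1}$ is $K$-quasiconformal and the change of variables formula holds. We use three more facts from \cite{aim}.
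\begin{itemize}
\item[(F1)] A $K$-quasiconformal map on $B_3$ is quasisymmetric on $\overline{B_{5/2}}$, with a modulus depending only on $K$. In particular, ${\rm diam}\,G(B_2)$, $|G(B_2)|^{1/2}$ and $\dist(G(B_2),G(\partial B_{5/2}))$ are comparable, with constants depending only on $K$.
\item[(F2)] (Astala \cite{astala}; see \cite[Chapter~13]{aim}.) If $G$ is $K$-quasiconformal on $B_{2r}$, $|G|\le3$, and $2\le s<2K/(K-1)$, then $\int_{B_r}|\nabla G|^s\le C(K,s,r)$.
\item[(F3)] The Cauchy transform $w$ of a compactly supported $f\in L^s(\C)$, $1<s<+\infty$, satisfies $\bar\partial w=f$ and $\|\partial w\|_{L^s}\le C(s)\|f\|_{L^s}$. In particular, $\|\nabla\psi\|_{L^s}\le C(s)\|\bar\partial\psi\|_{L^s}$ for $\psi\in C_c^\infty(\C;\C)$.
\end{itemize}

\section{Main results}\label{mainresults}
Our first theorem answers the question of Ball and Murat.

\begin{theorem}\label{THM1}
Let $1\le p<+\infty$, $n\ge3$ and $m\ge8$. There is a locally Lipschitz $W:\R^{m\times n}\to[0,+\infty)$, satisfying \eqref{growth} for some finite $q$, with the following properties.
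\begin{itemize}
\item[(i)] $W$ is $W^{1,1}$-quasiconvex, and hence $W^{1,p}$-quasiconvex.
\item[(ii)] For every nonempty bounded open $\O\subset\R^n$ there is a sequence $u_k\wto0$ in $W^{1,p}(\O;\R^m)$ with $\lim_{k\to\infty}J(u_k)<J(0)$.
\end{itemize}
\end{theorem}

The sequence in (ii) does not have fixed boundary values, and the usual cut-off is not available for our $W$. Four more components allow us to fix the boundary values as well. This settles the question in the form given in \cite{afgkk}.

\begin{theorem}\label{THM2}
Let $1\le p<+\infty$, $n\ge3$, $m\ge12$ and $\O=(0,1)^n$. There are a locally Lipschitz, $W^{1,1}$-quasiconvex $W:\R^{m\times n}\to[0,+\infty)$ satisfying \eqref{growth} for some finite $q$, a map $g\in W^{1,p}(\O;\R^m)$, and maps $y_k\in g+W_0^{1,p}(\O;\R^m)$ such that
$$y_k\wto g\ \mbox{ in }W^{1,p}(\O;\R^m)\qquad\mbox{and}\qquad\limsup_{k\to\infty}J(y_k)<J(g)<+\infty\ .$$
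\end{theorem}

\begin{remark}
In Theorem~\ref{THM1} we have $u_k(x)=k^{-1}\varphi(kx)$ for one periodic map $\varphi$. Thus $\{|\nabla u_k|^p\}$ is equi-integrable, and the failure is caused by oscillations alone. The distribution of $\nabla\varphi$ is a homogeneous $W^{1,p}$-gradient Young measure which violates Jensen's inequality for $W$. Hence $W^{1,p}$-quasiconvexity and closed $W^{1,p}$-quasiconvexity differ even for real-valued integrands.
\end{remark}

The loss of semicontinuity can destroy the existence of minimizers.

\begin{proposition}\label{nomin}
Let $n=3$, $m=8$ and $\O=(0,1)^3$. The integrand in Theorem~\ref{THM1} can be chosen so that $J(u)+\int_\O|u|^2\,\md x$ has no minimizer among the maps $u\in W^{1,p}(\O;\R^8)$ that vanish on $\partial(0,1)^2\times(0,1)$.
\end{proposition}

We finally turn to energies that control the inverse of the gradient, as in \cite{bkp}.

\begin{proposition}\label{det}
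Let $1\le p<+\infty$ and $n\ge11$. There is a continuous, $W^{1,1}$-quasiconvex $W:\R^{n\times n}\to[0,+\infty]$ which is finite exactly where $\det A>0$ and satisfies there
$$W(A)\ge c(-1+|A|^p+|A^{-1}|^p)\ ,$$
and for which the following holds. There are volume-preserving homeomorphisms $y_k$ of $\R^n$ such that $y_k$ and $y_k^{-1}$ converge weakly to the identity in $W^{1,p}_{\rm loc}$, and $\lim_{k\to\infty}J(y_k)<J({\rm id})$ for every nonempty bounded open $\O$.
\end{proposition}

\begin{remark}
The range of $p$ in Theorems~\ref{THM1} and \ref{THM2} is optimal, since real-valued quasiconvex integrands give sequentially weakly* lower semicontinuous functionals on $W^{1,\infty}$ \cite{morrey}. We do not claim that the dimensions or the exponent $q$ are optimal. In particular, our results do not cover $n=2$ or $m=n=3$, and we do not claim frame indifference in Proposition~\ref{det}.
\end{remark}

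\section{Auxiliary results}\label{aux}
It suffices to prove the results for large $p$. We fix $p\ge5$ and put
\begin{equation}\label{constants}
\gamma:=\frac1{2p}\ ,\qquad P:=\frac3{2\gamma}\ ,\qquad\sigma:=\frac1{8(P+1)}\ ,\qquad N:=\frac{20}\sigma\ .
\end{equation}
Note that $2\sigma<\gamma\le1/10$.

Maps into $\R^8\cong\C^3\times\C$ are written as $(U,v)$ with $U=(U_1,U_2,U_3)$. For $A\in\R^{8\times3}$ we denote by $A^U\in\R^{6\times2}$ the block that corresponds to $\nabla_zU$. Let $\xi_1:=(1,0)$, $\xi_2:=(0,1)$, $\xi_3:=(-1,-1)$, and define $\Phi:\R^2\to\C^3$ by
$$\Phi_l(z):=-i\exp(i\xi_l\cdot z)\ ,\qquad\mbox{so that}\qquad\nabla\Phi_l(z)=\exp(i\xi_l\cdot z)\,\xi_l\ ,\quad|\nabla\Phi|=2\ .$$
Let $V:\R^2\to\C$ be $2\pi{\mathbb Z}^2$-periodic, smooth outside $2\pi{\mathbb Z}^2$, and such that
$$V(z)=z|z|^{-\gamma}\qquad\mbox{for }|z|\le1\ .$$
Our periodic map is $\varphi(z,t):=(\Phi(z),V(z))$. It is bounded and continuous, and it belongs to $W^{1,p}_{\rm loc}(\R^3;\R^8)$. As it does not depend on $t$, we omit that argument. Put
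$$\Pi:=[-\pi,\pi]^2\setminus\{0\}\ ,\qquad\cK:=\{\nabla\varphi(\theta);\ \theta\in\Pi\}\subset\R^{8\times3}\ .$$
We have
\begin{equation}\label{sizeV}
|\nabla V(\theta)|\le C|\theta|^{-\gamma}\ \mbox{ on }\Pi\ ,\qquad|\nabla V(\theta)|\ge|\theta|^{-\gamma}\ \mbox{ if }0<|\theta|\le1\ .
\end{equation}
In particular, $\cK$ is closed. We penalize the distance from $\cK$ by
\begin{equation}\label{fj}
f_j(A):=\min\{j,(1+|A|)^N\}\,\dist^2(A,\cK)\ ,\qquad j=1,2,\ldots
\end{equation}
Each $f_j$ has quadratic growth, and $\dist^2(A,\cK)=f_1(A)\le f_j(A)\le C(1+|A|^{N+2})$.

To every $U$ we attach the complex-valued function
$$w=w[U]:=\im(U_1-U_2)+i\im(U_3-U_1-U_2)\ .$$
For $U=\Phi$ it equals
$$\cos x_2-\cos x_1+i\big(\cos x_1+\cos x_2-\cos(x_1+x_2)\big)=i+\tfrac12z^2+O(|z|^4)\ .$$
Therefore
\begin{equation}\label{branch}
|\partial w[\Phi](\theta)-\theta|+|\bar\partial w[\Phi](\theta)|\le C|\theta|^3\qquad\mbox{for }\theta\in\Pi\ .
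\end{equation}
Estimates \eqref{sizeV} and \eqref{branch} are the precise form of \eqref{tie}.

We first show that an intermediate mean value of $\nabla_zU$ detects the periodic pattern.

\begin{lemma}\label{torus}
For every $\eta>0$ there are $L\ge2$ and $\delta\in(0,\eta L^{-3}]$ with the following property. Let $y=(U,v)\in W^{1,2}(Z_L;\R^8)$ satisfy
$$\int_{Z_L}f_1(\nabla y)\,\md x\le\delta\qquad\mbox{and}\qquad\Big|\fint_{Z_1}\nabla_zU\,\md x\Big|=1\ .$$
Then there are $x_0=(z_0,0)$ and $\lambda\in\R$ with $|\lambda|\ge1/L$ and $x_0+\lambda Z_1\subset Z_L$ such that
$$\int_{Z_1}|\nabla_zU(x_0+\lambda x)-\nabla\Phi(z)|^2\,\md x\le\eta\ .$$
\end{lemma}

\begin{proof}
The upper bound on $\delta$ can be arranged afterwards. Suppose that for each $k\ge2$ there is a counterexample $(U^k,v^k)$ with $L=k$ and $\delta=1/k$. Choosing nearest points in $\cK$ measurably, we find functions $a^k_l$ with $|a^k_l|=1$ and $a^k_1a^k_2a^k_3=1$ such that
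$$\nabla_zU^k_l-a_l^k\xi_l\to0\ ,\qquad\partial_tU^k\to0\qquad\mbox{in }L^2_{\rm loc}(\R^3)\ .$$
After subtracting constants and passing to a subsequence, $U^k\wto U$ in $W^{1,2}_{\rm loc}$ and $a^k_l\wto a_l$ in $L^2_{\rm loc}$. Then $\nabla_zU_l=a_l\xi_l$ and $\partial_tU=0$, so $a_l$ is a function of $\xi_l\cdot z$ alone.

We have $\det(\xi_1,\xi_2)=\det(\xi_2,\xi_3)=\det(\xi_3,\xi_1)=1$. Hence $\det(\nabla_zU_1^k,\nabla_zU_2^k)-\overline{a_3^k}\to0$ in $L^1_{\rm loc}$, and similarly for the other two pairs. Since $2\times2$ minors converge in the sense of distributions,
$$a_1a_2=\overline{a_3}\ ,\qquad a_2a_3=\overline{a_1}\ ,\qquad a_3a_1=\overline{a_2}\ .$$
Thus $|a_l|^2=a_1a_2a_3$ for every $l$, and the common modulus of the $a_l$ equals its own square. It is both a function of $x_1$ and a function of $x_2$, so it is identically $0$ or identically $1$. The mean value condition excludes $0$. It follows that $a_l^k\to a_l$ and $\nabla U^k\to\nabla U$ strongly in $L^2_{\rm loc}$.

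The product $a_1(x_1)a_2(x_2)$ is a function of $x_1+x_2$. Integrating it against a test function of one variable shows that $a_1$ and $a_2$ are smooth. Then $a_1'a_2=a_1a_2'$, so $a_1'/a_1$ and $a_2'/a_2$ equal the same imaginary constant. Consequently $\nabla_zU=\nabla\Phi(\alpha z+z_*)$ for some $\alpha\in\R$ and $z_*\in\R^2$. As $|\nabla\Phi|=2$, the mean value condition gives $\alpha\ne0$. For large $k$, the choice $\lambda=1/\alpha$, $z_0=-z_*/\alpha$ now satisfies the conclusion, which is a contradiction.
\end{proof}

We next study the component $v$. For $0<k<1$ consider the closed convex cone
$$\cC_k:=\{X\in\R^{2\times2};\ \|X-aI\|\le ka\mbox{ for some }a\ge0\}\ .$$
Its nonzero elements have positive determinant, and the ratio of their singular values is at most $(1+k)/(1-k)$. We fix
$$k_0:=\frac\gamma{2-\gamma}\ <\ k_1:=\frac{3\gamma}5\ ,\qquad K:=\frac{1+k_1}{1-k_1}\ .$$
For $0<|\theta|\le1$ the matrix $\nabla V(\theta)$ is symmetric with eigenvalues $|\theta|^{-\gamma}$ and $(1-\gamma)|\theta|^{-\gamma}$, so it lies in $\cC_{k_0}$. Hence there is $C_0$ such that
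\begin{equation}\label{nearcone}
\dist(\nabla V(\theta),\cC_{k_0})\le C_0\qquad\mbox{for all }\theta\in\Pi\ .
\end{equation}
The following consequence of Astala's theorem is standard.

\begin{lemma}\label{inverse}
If $G$ is $K$-quasiconformal on $B_{3r}$, then $\fint_{B_{2r}}|\nabla G|^{-P}\le C\big(\fint_{B_{2r}}|\nabla G|\big)^{-P}$.
\end{lemma}

\begin{proof}
We may assume that $r=1$ and $|G(B_2)|=1$. Then $\int_{B_2}|\nabla G|^2\le2K$, so it is enough to bound the left-hand side by a constant. By (F1), $G(B_2)$ is covered by a bounded number of discs of a fixed radius whose doubles lie in $G(B_3)$. Since $2/(K-1)=5/(3\gamma)-1>P$, we may apply (F2) to $G^{-1}$ with $s=P+2$. A change of variables gives
\[\int_{B_2}|\nabla G|^{-P}\le\int_{G(B_2)}|\nabla G^{-1}|^{P+2}\le C\ .\qedhere\]
\end{proof}

The next lemma says that a gradient which is large on average and close to $\cC_{k_0}$ is rarely small. We prove it by making the gradient invertible through a correction on a small set. The orthogonal corrections of \cite{bkp} do not preserve orientation, so we average at a variable radius instead. See \cite{mueller} for truncation by local averaging, and \cite{kovalev} for the quasiconformality of monotone maps.

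\begin{lemma}\label{repair}
Let $v\in W^{1,2}(B_{4r};\R^2)$, $e:=\dist(\nabla v,\cC_{k_0})$ and $T>0$. If $R:=\fint_{B_r}(|\nabla v|-e)$ is positive, then
\begin{equation}\label{rare}
\fint_{B_r}\Big(1+\frac{|\nabla v|}T\Big)^{-P}\le C\Big(\frac TR\Big)^P+\frac C{T^2}\fint_{B_{4r}}e^2\,\one_{\{e>T\}}\ .
\end{equation}
\end{lemma}

\begin{proof}
Write $\nabla v=X+Y$ with $X\in\cC_{k_0}$ and $|Y|=e$. Extend $e$ by zero, and let $O$ be the open set where its centered maximal function exceeds $2T$. On $O$ the maximal function of $e\one_{\{e>T\}}$ exceeds $T$, so
\begin{equation}\label{sizeO}
|O|\le CT^{-2}\int_{B_{4r}}e^2\,\one_{\{e>T\}}\ .
\end{equation}
The left-hand side of \eqref{rare} is at most $1$, so we may assume that $|O|<\pi r^2$. Then $\varrho:=\dist(\cdot,\R^2\setminus O)<r$.

Put $\beta:=(k_1-k_0)/2$ and $\Psi_\zeta(z):=z+\beta\varrho(z)\zeta$ for $\zeta\in B_1$. Each $\Psi_\zeta$ is a bi-Lipschitz homeomorphism of the plane with $\|\nabla\Psi_\zeta-I\|\le\beta$, and it moves points by less than $r$. With $C_1:=16/(\beta^2k_1)$ define
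$$G(z):=\fint_{B_1}v(\Psi_\zeta(z))\,\md\zeta+C_1Tz\ ,\qquad z\in B_{3r}\ .$$
Then $G\in W^{1,2}(B_{3r};\R^2)$ and $\nabla G=\widetilde X+\widetilde Y+C_1TI$, where
$$\widetilde X:=\fint_{B_1}(X\circ\Psi_\zeta)\nabla\Psi_\zeta\,\md\zeta\ ,\qquad\widetilde Y:=\fint_{B_1}(Y\circ\Psi_\zeta)\nabla\Psi_\zeta\,\md\zeta\ .$$
Since $\varrho=0$ and $\nabla\varrho=0$ a.e.\ outside $O$,
\begin{equation}\label{offO}
\nabla G=\nabla v+C_1TI\qquad\mbox{a.e.\ in }B_{3r}\setminus O\ .
\end{equation}

If matrices $X_0$ and $S$ satisfy $\|X_0-aI\|\le k_0a$ and $\|S-I\|\le\beta$, then
\begin{equation}\label{trace}
\|X_0S-aI\|\le k_1a\qquad\mbox{and}\qquad\tr(X_0S)\ge2(1-k_1)a\ge\tfrac12|X_0|\ .
\end{equation}
By convexity, $\widetilde X\in\cC_{k_1}$. For $z\in O$, the disc $B_{\beta\varrho(z)}(z)$ lies in a disc of radius $2\varrho(z)$ centered outside $O$. This gives $|\widetilde Y|\le16T/\beta^2$ a.e.\ in $O$. Outside $O$ we have $|\widetilde Y|=e\le2T$ a.e. Thus $\|\widetilde Y\|\le k_1C_1T$, and $\widetilde Y+C_1TI\in\cC_{k_1}$.

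We conclude that $\nabla G\in\cC_{k_1}$ and $\nabla G\,\xi\cdot\xi\ge cT|\xi|^2$ a.e., for all $\xi\in\R^2$. Hence $G$ is continuous and strictly monotone on the disc $B_{3r}$, so it is $K$-quasiconformal. Moreover, $\Psi_\zeta(B_{2r})\supset B_r$ and $\det\nabla\Psi_\zeta\le2$. By \eqref{trace},
$$\int_{B_{2r}}\tr\nabla G\ge\int_{B_{2r}}\tr\widetilde X\ge\frac14\int_{B_r}|X|\ge\frac\pi4r^2R\ .$$
Lemma~\ref{inverse} yields $\fint_{B_{2r}}|\nabla G|^{-P}\le CR^{-P}$. By \eqref{offO}, the integrand on the left of \eqref{rare} is at most $CT^P|\nabla G|^{-P}$ outside $O$. On $O$ we use \eqref{sizeO}.
\end{proof}

We apply this to horizontal sections of a map. By a \emph{slice} we mean a map $(U,v)\in W^{1,2}(B_1;\R^8)$ together with a function $b\in L^2(B_1;\R^8)$, which stands for the derivative in $t$. For a slice we write
$$A:=(\nabla(U,v)\,|\,b)\ ,\qquad E_j:=\int_{B_1}f_j(A)\,\md z\ ,\qquad d:=\dist(A,\cK)\ ,\qquad e:=\dist(\nabla v,\cC_{k_0})\ ,$$
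and $w:=w[U]$. We also choose a measurable $\theta:B_1\to\Pi\subset\C$ with $|A-\nabla\varphi(\theta)|=d$. Note that $|b|\le d$.

\begin{lemma}\label{onescale}
There is $r_*>0$ such that the following holds. Suppose that $0<r\le r_*$, $B_{4r}(z_0)\subset B_1$, $j\ge r^{-20}$, and that a slice satisfies $E_j\le r^{-8}$. Then
\begin{equation}\label{smalle}
\fint_{B_r(z_0)}e\le2r^{-\sigma}\ .
\end{equation}
If in addition $\fint_{B_r(z_0)}|\nabla v|\ge r^{\sigma-\gamma}$, then
\begin{equation}\label{accurate}
\fint_{B_r(z_0)}\big(d+|\partial w-\theta|^{9/8}+|\bar\partial w|^{9/8}\big)\le Cr^{5/4}\ .
\end{equation}
\end{lemma}

\begin{proof}
Put $T:=r^{-\sigma}$ and $d_*:=d\,\one_{\{|A|>T\}}$. Where $|A|>T$, the weight in \eqref{fj} is at least $r^{-20}$. Hence $\int_{B_1}d_*^2\le r^{12}$, and the means of $d_*^2$ over $B_r(z_0)$ and $B_{4r}(z_0)$ are at most $r^{10}$.

Let $r_*$ be so small that $T\ge\max\{2,2C_0,\dist(0,\cK)\}$. Where $|A|\le T$ we have $e\le T$ and $d\le2T$. By \eqref{nearcone}, $e\le C_0+d$ everywhere. Therefore $e\one_{\{e>T\}}\le2d_*$, which implies \eqref{smalle}.

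Now assume the lower bound on the mean of $|\nabla v|$. Since $2\sigma<\gamma$, Lemma~\ref{repair} applies with $R\ge\frac12r^{\sigma-\gamma}$ if $r_*$ is small. For $\chi:=(1+|\nabla v|/T)^{-P}$ it gives, by \eqref{constants},
$$T^2\fint_{B_r(z_0)}\chi\le Cr^{\gamma P-2\sigma(P+1)}+Cr^{10}\le Cr^{5/4}\ .$$
Where $|A|\le T$ we have $\chi\ge2^{-P}$. Thus $d+d^2\le CT^2\chi+d_*+d_*^2$, and
$$\fint_{B_r(z_0)}(d+d^2)\le Cr^{5/4}\ .$$
Where $d\le1$, \eqref{sizeV} gives $1+|\nabla v|/T\le C|\theta|^{-\gamma}$, that is, $|\theta|^{3/2}\le C\chi$. As $\theta$ is bounded, $|\theta|^{3/2}\le C(\chi+d)$ everywhere. Finally, by \eqref{branch},
$$\big(|\partial w-\theta|+|\bar\partial w|\big)^{9/8}\le C(|\theta|^3+d)^{9/8}\le C(|\theta|^{3/2}+d+d^2)\ .$$
Together these bounds prove \eqref{accurate}.
\end{proof}

In the mean $L^{9/8}$ norm, \eqref{accurate} bounds $\bar\partial w$ by $Cr^{10/9}$. This is much smaller than $r$, the size of $\partial w$ at distance $r$ from the branch point. We can therefore follow the branch point to smaller and smaller scales by a Campanato-type iteration.

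\begin{proposition}\label{descent}
There are $\eta,\kappa\in(0,1)$ and $r_0\in(0,1/16)$ with the following property. Let $r_l:=\kappa^lr_0$, let $l_*\ge0$ be an integer, and let $j\ge r_{l_*}^{-20}$. If a slice satisfies
\begin{equation}\label{start}
E_j+\int_{B_1}|\nabla U-\nabla\Phi|^2\,\md z\le\eta\ ,
\end{equation}
then for each $l\le l_*$ there is $z_l\in B_{1/2}$ such that
\begin{equation}\label{large}
\fint_{B_{r_l}(z_l)}|\nabla v|\ge\tfrac14r_l^{-\gamma}\ .
\end{equation}
\end{proposition}

\begin{proof}
By Cauchy's estimates there is an absolute constant $C_*$ such that every holomorphic function $h$ on a disc $B_r(a)$ satisfies
\begin{equation}\label{cauchy}
|h(a)|+r|h'(a)|+r^2\sup_{B_{r/2}(a)}|h''|\le\frac{C_*}2\fint_{B_r(a)}|h|\ .
\end{equation}
Fix $\kappa\le1/4$ with $4C_*\kappa^2\le\kappa^{11/10}$. We then take $r_0$ small, and finally $\eta$ small.

We construct $z_l,\mu_l\in\C$ for $l\le l_*$ such that
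\begin{equation}\label{drift}
|z_l|+|\mu_l-1|\le3C_*\sum_{s<l}r_s^{1/10}
\end{equation}
and, on $D_l:=B_{r_l}(z_l)$,
\begin{equation}\label{induction}
\fint_{D_l}|\partial w-\mu_l(z-z_l)|\le r_l^{11/10}\ ,\qquad\fint_{D_l}|\theta|\le4r_l\ ,\qquad\fint_{D_l}d\le\frac14\ .
\end{equation}
For small $r_0$, the right-hand side of \eqref{drift} is less than $1/2$ for all $l$.

\medskip\noindent{\it Step 1.} We show that \eqref{induction} implies \eqref{large}. By Chebyshev's inequality, $|\theta|\le16r_l$ and $d\le1$ hold simultaneously on at least half of $D_l$. There $|\nabla v|\ge(16r_l)^{-\gamma}-1$ by \eqref{sizeV}. Since $16^{-\gamma}\ge3/4$, this gives \eqref{large} if $r_0$ is small.

\medskip\noindent{\it Step 2.} We start with $z_0=0$ and $\mu_0=1$. Comparing $\nabla\Phi(\theta(z))$ with $\nabla\Phi(z)$, and using \eqref{branch}, we get
$$|\theta|\le|z|+C(d+|\nabla U-\nabla\Phi|)\ ,\qquad|\partial w-z|\le C(|z|^3+|\nabla U-\nabla\Phi|)\ .$$
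Hence \eqref{start} implies \eqref{induction} for $l=0$ if $r_0$, and then $\eta$, are small.

\medskip\noindent{\it Step 3.} Suppose that \eqref{drift} and \eqref{induction} hold for some $l<l_*$, and write $r=r_l$. By Step~1, Lemma~\ref{onescale} gives \eqref{accurate} on $D_l$. Let $w_1$ be the Cauchy transform of $\one_{D_l}\bar\partial w$. By (F3) with $s=9/8$ and H\"older's inequality,
\begin{equation}\label{error}
\fint_{D_l}\big(|\partial w_1|+|\partial w-\theta|+d\big)\le Cr^{10/9}\ .
\end{equation}
The function $h:=\partial(w-w_1)$ is holomorphic in $D_l$. Since $10/9>11/10$, we have $\fint_{D_l}|h-\mu_l(z-z_l)|\le2r^{11/10}$ for small $r_0$. We apply \eqref{cauchy} to this difference and put
$$\mu_{l+1}:=h'(z_l)\ ,\qquad z_{l+1}:=z_l-h(z_l)/\mu_{l+1}\ .$$
Then $|\mu_{l+1}-\mu_l|\le C_*r^{1/10}$, so $1/2\le|\mu_{l+1}|\le3/2$. Moreover, $|z_{l+1}-z_l|\le2C_*r^{11/10}\le\kappa r$ for small $r_0$. This proves \eqref{drift} for $l+1$ and shows that $D_{l+1}\subset B_{2\kappa r}(z_l)\subset B_{r/2}(z_l)$.

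The function $\mu_{l+1}(z-z_{l+1})$ is the first-order Taylor polynomial of $h$ at $z_l$. Hence
$$|h-\mu_{l+1}(z-z_{l+1})|\le2C_*\kappa^2r^{11/10}\le\tfrac12r_{l+1}^{11/10}\qquad\mbox{on }D_{l+1}\ .$$
The mean over $D_{l+1}$ of the integrand in \eqref{error} is at most $C\kappa^{-2}r^{10/9}$, which is at most $\frac12r_{l+1}^{11/10}$ for small $r_0$. These two bounds give the first and third inequalities in \eqref{induction} for $l+1$. They also give $\fint_{D_{l+1}}|\theta|\le\frac32r_{l+1}+r_{l+1}^{11/10}\le4r_{l+1}$. None of the smallness conditions depends on $l$, $l_*$ or $j$.
\end{proof}

We now show that the singularity cannot end in the vertical direction.

\begin{proposition}\label{persistence}
Let $\eta$ be as in Proposition~\ref{descent}, and let $\ell\ge2$, $E>0$ and $F\in\R^{8\times3}$. There is $j\in\N$ such that no map $y=(U,v)\in W^{1,2}(B_1\times(-\ell,\ell);\R^8)$ satisfies all of
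$$\int_{Z_1}\big(f_j(\nabla y)+|\nabla_zU-\nabla\Phi|^2\big)\le2\eta\ ,\qquad\int_{B_1\times(-\ell,\ell)}f_j(\nabla y)\le E\ ,\qquad\nabla y=F\ \mbox{ for }t>\ell-1\ .$$
\end{proposition}

\begin{proof}
Let $r=r_{l_*}$ be small, depending only on $p$, $\ell$, $E$ and $F$, and let $j\ge r^{-20}$. Suppose that $y$ exists. The map $t\mapsto y(\cdot,t)\in L^2(B_1;\R^8)$ is absolutely continuous. For a.e.\ $t$, the pair $y(\cdot,t)$, $\partial_ty(\cdot,t)$ is a slice with $A=\nabla y(\cdot,t)$; we denote its energy by $E_j(t)$. One of these slices, at a height $t_0\in(-1,1)$, satisfies \eqref{start}. Let $a:=z_{l_*}$ be the point that Proposition~\ref{descent} gives for it.

Choose $\psi\in C_c^\infty(B_{2r}(a))$ with $0\le\psi\le1$, $\psi=1$ on $B_r(a)$ and $|\nabla\psi|\le2/r$. The function
$$\Gamma(t):=-r^{-2}\int_{B_1}\nabla\psi(z)\cdot v(z,t)\,\md z$$
is absolutely continuous, and on each of our slices it equals $r^{-2}\int\psi\tr\nabla_zv$. Since $|\partial_tv|\le d$,
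\begin{equation}\label{derivative}
|\Gamma'(t)|\le Cr^{-1}\fint_{B_{2r}(a)}d(\cdot,t)\qquad\mbox{for a.e.\ }t\ .
\end{equation}
By \eqref{trace} with $S=I$, we have $\tr\nabla_zv\ge\frac12|\nabla_zv|-2e$. Using \eqref{large}, and \eqref{smalle} with radius $2r$, we obtain
$$\Gamma(t_0)\ge\frac\pi8r^{-\gamma}-Cr^{-\sigma}\ge\frac14r^{-\gamma}\ .$$

Consider a slice on which \eqref{derivative} holds and $\Gamma(t)\ge\frac18r^{-\gamma}$. On it, $\fint_{B_{2r}(a)}|\nabla_zv|\ge cr^{-\gamma}\ge(2r)^{\sigma-\gamma}$. If $E_j(t)\le(2r)^{-8}$, then \eqref{accurate} with radius $2r$ gives $|\Gamma'(t)|\le Cr^{1/4}$. If $E_j(t)>(2r)^{-8}$, then the Cauchy--Schwarz inequality gives
$$|\Gamma'(t)|\le Cr^{-2}E_j(t)^{1/2}\le Cr^2E_j(t)\ .$$
The integral of $|\Gamma'|$ over $\{\Gamma\ge\frac18r^{-\gamma}\}$ is therefore at most $Cr^{1/4}(2\ell+E)$. For small $r$ this is less than $\frac18r^{-\gamma}$, so $\Gamma>\frac18r^{-\gamma}$ on all of $(-\ell,\ell)$. But $\Gamma(t)\le C|F|$ for $t>\ell-1$. For small $r$ this is a contradiction.
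\end{proof}

\section{Proofs of the main results}\label{mains}

\subsection{Construction of the integrand}
Define
$$H(A):=\sup_{j\in\N}Qf_j(A)\ ,\qquad A\in\R^{8\times3}\ .$$
Then $0\le H(A)\le C(1+|A|^{N+2})$ and $H=0$ on $\cK$. As a supremum of $W^{1,2}$-quasiconvex functions, $H$ is $W^{1,2}$-quasiconvex, and so it is locally Lipschitz. The results of Section~\ref{aux} combine into the following lower bound.

\begin{proposition}\label{gap}
There are $L\ge2$ and $\delta_0>0$ with the following property. Let $u=(U,v)\in W^{1,2}_{\rm loc}(\R^3;\R^8)$ have constant gradient outside a bounded set, and let $H(\nabla u)\in L^1_{\rm loc}(\R^3)$. Then, for all $x\in\R^3$ and $r>0$,
$$\Big|\fint_{x+Z_r}\nabla_zU\Big|=1\qquad\mbox{implies}\qquad\fint_{x+Z_{Lr}}H(\nabla u)\ge\delta_0\ .$$
\end{proposition}

\begin{proof}
Take $\eta$ from Proposition~\ref{descent}, then $L$ and $\delta$ from Lemma~\ref{torus}, and put $\delta_0:=\delta/|Z_L|$. By translation and scaling we may assume that $x=0$ and $r=1$. Suppose that the mean value condition holds and that $\int_{Z_L}H(\nabla u)<\delta$. Choose $\ell_0>L$ and $F$ such that $\nabla u=F$ outside $Z_{\ell_0}$, and put $E_0:=1+\int_{Z_{\ell_0}}H(\nabla u)$.

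Fix any $j$. We apply \eqref{relax} to $f_j$ separately in $Z_1$, in $Z_L\setminus\overline{Z_1}$, and in $Z_{\ell_0}\setminus\overline{Z_L}$. Since $Qf_j\le H$, we obtain $y\in W^{1,2}_{\rm loc}(\R^3;\R^8)$ which equals $u$ on $\partial Z_1$ and outside $Z_{\ell_0}$, and satisfies
$$\int_{Z_L}f_j(\nabla y)\le\delta\ ,\qquad\int_{Z_{\ell_0}}f_j(\nabla y)\le E_0\ .$$
The gradients of $y$ and $u$ have the same mean on $Z_1$. Hence Lemma~\ref{torus} provides $x_0=(z_0,0)$ and $\lambda$ for $y$.

Put $\tilde y(x):=\lambda^{-1}y(x_0+\lambda x)$. As $|\lambda|^{-3}\delta\le\eta$, this map satisfies the first condition of Proposition~\ref{persistence}. As $|\lambda|\ge1/L$, it satisfies the other two with
$$\ell:=L\ell_0+1\ ,\qquad E:=L^3E_0+C\ell(1+|F|^{N+2})\ .$$
The data $\ell$, $E$ and $F$ do not depend on $j$, and $j$ was arbitrary. This contradicts Proposition~\ref{persistence}.
\end{proof}

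Let ${\mathcal M}\rho(x):=\sup_{r>0}\fint_{x+Z_r}|\rho|$. Choose $C_2\ge1$ so that the maximal inequality $|\{{\mathcal M}\rho\ge s\}|\le C_2s^{-1}\|\rho\|_{L^1}$ holds for all $\rho\in L^1(\R^3)$ and $s>0$. With $\Lambda:=(1+C_2)/\delta_0$ we define
\begin{equation}\label{W0}
W_0(A):=\begin{cases}
\max\{\Lambda H(A),1\}&\mbox{ if }|A^U|<1\ ,\\
\Lambda H(A)&\mbox{ if }|A^U|\ge1\ .
\end{cases}
\end{equation}

\begin{proposition}\label{integrand}
The function $W_0$ is locally Lipschitz and $W^{1,2}$-quasiconvex. It satisfies
$$0\le W_0(A)\le C(1+|A|^{N+2})\ ,\qquad W_0=0\ \mbox{ on }\cK\ ,\qquad W_0(0)\ge1\ .$$
\end{proposition}

\begin{proof}
The displayed properties are clear, because $|A^U|=2$ on $\cK$. Proposition~\ref{gap}, applied to affine maps, shows that
\begin{equation}\label{sphere}
\Lambda H(A)\ge2\qquad\mbox{whenever }|A^U|=1\ .
\end{equation}
So $W_0=\Lambda H$ near every such matrix, and $W_0$ is locally Lipschitz.

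Let $u(x)=Fx+\psi(x)$, where $\psi\in W^{1,2}(\R^3;\R^8)$ has compact support, and write $u=(U,v)$. We verify \eqref{qc2} at $F$. If $W_0(F)=\Lambda H(F)$, it follows from $W_0\ge\Lambda H$ and the $W^{1,2}$-quasiconvexity of $H$. Otherwise
$$|F^U|<1\ ,\qquad\Lambda H(F)<1\ ,\qquad W_0(F)=1\ .$$
We may assume that $H(\nabla u)\in L^1_{\rm loc}$, for otherwise the integral in \eqref{qc2} is $+\infty$. Put
$$\rho:=\max\{\Lambda H(\nabla u)-1,0\}\in L^1(\R^3)\ ,\qquad\Sigma:=\{x;\ W_0(\nabla u(x))<1\}\ .$$
Then $W_0(\nabla u)-1\ge\rho-\one_\Sigma$. It remains to prove that $|\Sigma|\le\int\rho$.

Let $x\in\Sigma$ be a Lebesgue point of $\nabla u$. By \eqref{W0} and \eqref{sphere}, $|\nabla_zU(x)|>1$. The continuous function $r\mapsto|\fint_{x+Z_r}\nabla_zU|$ is therefore greater than $1$ for small $r$, and it tends to $|F^U|<1$ as $r\to\infty$. Hence it equals $1$ for some $r$. By Proposition~\ref{gap},
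$${\mathcal M}\rho(x)\ge\Lambda\delta_0-1=C_2\ .$$
The maximal inequality now gives $|\Sigma|\le\int\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM1}]
For $A\in\R^{m\times n}$ let $A'$ be its upper left $8\times3$ block, and put
\begin{equation}\label{W}
W(A):=W_0(A')+\varepsilon|A|^p\ ,\qquad\mbox{where}\quad0<\varepsilon\fint_\Pi|\nabla\varphi|^p<1\ .
\end{equation}
Then $W$ is locally Lipschitz and satisfies \eqref{growth} with $q=N+2$. By Fubini's theorem, $A\mapsto W_0(A')$ satisfies \eqref{qc2} for compactly supported $\psi\in W^{1,2}$. A compactly supported $\psi\in W^{1,1}$ for which the integral in \eqref{qc2} is finite for $W$ belongs to $W^{1,p}$, and hence to $W^{1,2}$. Since $|A|^p$ is convex, (i) follows.

For (ii), regard $\varphi$ as a map from $\R^n$ to $\R^m$ by adding zero components, and put $u_k(x):=k^{-1}\varphi(kx)$. Then $u_k\wto0$ in $W^{1,p}(\O;\R^m)$ and $(\nabla u_k)'\in\cK$ a.e. By periodicity,
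\[\lim_{k\to\infty}J(u_k)=\varepsilon|\O|\fint_\Pi|\nabla\varphi|^p<|\O|\le J(0)\ .\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{det}]
Construct $W_0$ and $\varphi$ with $s:=np$ in place of $p$. For $A\in\R^{n\times n}$ let $A''$ be the block formed by rows $4,\ldots,11$ and columns $1,2,3$. Put
$$W(A):=W_0(A'')+\varepsilon\big(|A|^s+(\det A)^{-s}\big)\quad\mbox{if }\det A>0\ ,\qquad W(A):=+\infty\quad\mbox{otherwise}.$$
This function is continuous. The lower bound follows from $|A^{-1}|\le C|A|^{n-1}/\det A$ and Young's inequality. A test map of finite energy, extended by zero, belongs to $W^{1,s}$ with $s\ge n$. So it does not change the mean of the determinant. Jensen's inequality, Fubini's theorem and Proposition~\ref{integrand} then give \eqref{qc}.

Let $y_k$ be the map that adds $k^{-1}\varphi(kx_1,kx_2)$ to the coordinates $x_4,\ldots,x_{11}$ and keeps the others. Its inverse subtracts the same quantity, and $\det\nabla y_k=1$. Both maps converge weakly to the identity in $W^{1,s}_{\rm loc}$. Moreover, $\lim_kJ(y_k)\le C\varepsilon|\O|$ and $J({\rm id})\ge|\O|$. It remains to take $\varepsilon$ small.
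\end{proof}

\subsection{Fixed boundary values}
We first describe a cut-off that does not touch the singular lines inside the domain. Divide $(0,1)^2$ into $k^2$ equal squares, and let $d_k(z)\le1/k$ be the distance from $z$ to the set of their centers. The map
$$\varphi_k(z):=\frac1{2\pi k}\Big(\varphi\big(2\pi kz+(\pi,\pi)\big)-\varphi(0)\Big)$$
is singular exactly at these centers. It satisfies $\nabla\varphi_k\in\cK$ a.e.\ and $|\nabla\varphi_k|+|\varphi_k|/d_k\le C(kd_k)^{-\gamma}$.

Let $\tau(t):=\min\{t,1-t\}$. On $(0,1)^3$ define
$$\chi_k^0:=\min\Big\{1,\frac{\dist(z,\partial(0,1)^2)}{d_k(z)}\Big\}\ ,\qquad\chi_k:=\min\Big\{\chi_k^0,\frac{\tau(t)}{d_k(z)}\Big\}\ ,\qquad u_k^0:=\chi_k^0\varphi_k\ ,\qquad u_k:=\chi_k\varphi_k\ .$$
The gradients of $\chi_k^0$ and $\chi_k$ are bounded by $2/d_k$, so
\begin{equation}\label{cutoff}
|\nabla u_k^0|+|\nabla u_k|\le C(kd_k)^{-\gamma}\ .
\end{equation}
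Both sequences are therefore bounded in $W^{1,p}$. They are continuous on the closed cube and tend to zero uniformly. The maps $u_k^0$ vanish on the four lateral faces, and the maps $u_k$ vanish on the whole boundary.

The centers have distance at least $1/(2k)$ from $\partial(0,1)^2$. Hence $d_k>1/(4k)$ wherever $\chi_k^0<1$, and we get
\begin{equation}\label{lateral}
|\nabla u_k^0|+|\nabla u_k|\le C\ \mbox{ on }\{\chi_k^0<1\}\ ,\qquad|\{\chi_k^0<1\}|\le C/k\ .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{nomin}]
Take $W$ from \eqref{W}. By \eqref{lateral}, $\int_\O W_0(\nabla u_k^0)\to0$. If $\varepsilon$ is small, the infimum is thus less than $1\le J(0)$, so $0$ is not a minimizer.

The functions $f_j$ do not change when the sign of the third column is reversed. The same is then true of $Qf_j$, $H$ and $W$. Suppose that $u$ is a minimizer. Extend it to $(0,2)^3$, evenly across $t=1$ and periodically in $z$. The map $x\mapsto\frac12u(2x)$ is admissible and has the same value of $J$, while its squared $L^2$ norm is one quarter of that of $u$. Hence $u=0$, which is a contradiction.
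\end{proof}

To fix the values on the top and bottom faces, we must pay for the ends of the singular lines. We do so with additional components that can be very singular at the boundary, but not in the interior.

\begin{proof}[Proof of Theorem~\ref{THM2}]
{\it Step 1. The integrand.} Put $M:=N+3$. For $X\in\R^{4\times3}$, with columns $X_1,X_2,X_3\in\C^2$, define the convex function
$$\Upsilon(X):=\big(|X_1+iX_3|+|X_2|\big)^M\ .$$
Apply (F3) in the planes $x_2={\rm const}$, and use mollification. This gives $C_3$ such that
\begin{equation}\label{CZ}
\int_{\R^3}|\nabla\psi|^M\le C_3\int_{\R^3}\Upsilon(\nabla\psi)
\end{equation}
for all compactly supported $\psi\in W^{1,1}(\R^3;\C^2)$. Let
$$\Theta_0(X):=C_3\Upsilon(X)-|X|^M\ ,\qquad\Theta:=\inf_{l\in\N}Q\big(\max\{\Theta_0,-l\}\big)\ .$$
If $\psi\in W_0^{1,\infty}((0,1)^3;\C^2)$, we can extend $Xx+\psi$ to a compactly supported map by cutting off $Xx$ outside the cube. Then \eqref{CZ} gives $\int_{(0,1)^3}\Theta_0(X+\nabla\psi)\ge-C|X|^M$. Therefore
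\begin{equation}\label{Theta}
-C|X|^M\le\Theta(X)\le\Theta_0(X)\ .
\end{equation}
By monotone convergence $\Theta$ is $W^{1,M}$-quasiconvex, and so it is locally Lipschitz.

On $\R^{12\times3}=\R^{8\times3}\times\R^{4\times3}$ define
$$W_1(A,X):=\max\{W_0(A)+\Theta(X),0\}+\Upsilon(X)\ .$$
This function is $W^{1,2}$-quasiconvex. Indeed, if a test map in $W_0^{1,2}$ has finite energy, then its last four components belong to $W^{1,M}$ by \eqref{CZ}. So \eqref{qc} holds along it for each of $W_0$, $\Theta$ and $\Upsilon$. Jensen's inequality for the increasing convex function $\max\{\cdot,0\}$ then gives \eqref{qc} for $W_1$.

Let $W(A)$ be the value of $W_1$ on the upper left $12\times3$ block of $A\in\R^{m\times n}$, plus $\varepsilon|A|^p$. As in the proof of Theorem~\ref{THM1}, $W$ is locally Lipschitz and $W^{1,1}$-quasiconvex for every $\varepsilon>0$. It satisfies \eqref{growth} with $q=M$.

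\medskip\noindent{\it Step 2. The boundary datum.} We use a pair of lacunary series, as in \cite{ramey-ullrich}. For a large number $b$ and $\im\zeta>0$ put
$$S(\zeta):=\Big(\sum_{l\ge0\ {\rm even}}b^{\gamma l}\exp(ib^l\zeta)\ ,\ \sum_{l\ge1\ {\rm odd}}b^{\gamma l}\exp(ib^l\zeta)\Big)\in\C^2\ .$$
If $b^{-l-1}<\im\zeta\le b^{-l}$, the $l$-th term has modulus at least $b^{\gamma l}/3$. The moduli of the other terms of the same parity add up to at most
$$b^{\gamma l}\Big(\frac1{b^{2\gamma}-1}+\sum_{s\ge1}b^{2\gamma s}\exp(-b^{2s-1})\Big)\le\frac{b^{\gamma l}}6$$
for large $b$. This, and summation of the moduli of all terms, show that
$$c(\im\zeta)^{-\gamma}\le|S(\zeta)|\le C(\im\zeta)^{-\gamma}\qquad\mbox{for }0<\im\zeta\le1\ .$$

For $\alpha>0$ let $h$ be a primitive of $\alpha(S(\zeta)+S(i-\zeta))$ in the strip $0<\im\zeta<1$. We regard $h$ as a function of $(z,t)$ through $\zeta=x_1+it$. Then $\Upsilon(\nabla h)=0$ and $|\nabla h|\le C\alpha\tau^{-\gamma}$. Since $\gamma p=1/2$, we have $h\in W^{1,p}((0,1)^3;\C^2)$. Also, $|\nabla h|\ge c\alpha\tau^{-\gamma}$ when $\tau$ is small. By \eqref{Theta}, we can fix $\alpha$ so small that
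\begin{equation}\label{absorb}
\Theta(\nabla h)\le0\ \mbox{ everywhere},\qquad\Theta(\nabla h)\le-c\tau^{-\gamma M}\ \mbox{ for small }\tau,\qquad\Theta(\nabla h)\ge-\tfrac12\ \mbox{ for }\tau>\tfrac13\ .
\end{equation}
Put $g:=(0,h,0)$, with values in $\R^8\times\R^4\times\R^{m-12}$.

\medskip\noindent{\it Step 3. The sequence.} Write points of $\O$ as $(z,t,x')$ with $x'\in(0,1)^{n-3}$. Let $\lambda(x'):=\dist(x',\partial(0,1)^{n-3})$ if $n>3$, and $\lambda:=1$ if $n=3$. Put $\O':=\{x\in\O;\ z\in(0,\lambda)^2\}$ and
$$\tilde u_k(z,t,x'):=\lambda\,u_k(z/\lambda,t)\ \mbox{ in }\O'\ ,\qquad\tilde u_k:=0\ \mbox{ in }\O\setminus\O'\ ,\qquad y_k:=(\tilde u_k,h,0)\ .$$
In $\O'$ we have $|\nabla\tilde u_k|\le C(|u_k|+|\nabla u_k|)(z/\lambda,t)$. So $\{\tilde u_k\}$ is bounded in $W_0^{1,p}(\O;\R^8)$ and tends to zero uniformly. Hence $y_k\in g+W_0^{1,p}(\O;\R^m)$ and $y_k\wto g$.

Let $A_k$ consist of the first three columns of $\nabla\tilde u_k$. In $\O'$ it equals $(\nabla_zu_k\,|\,\lambda\partial_tu_k)$, evaluated at $(z/\lambda,t)$. We distinguish three cases according to the position of that point, ignoring null sets.
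\begin{itemize}
\item If $\chi_k=1$, then $A_k\in\cK$. So $W_1(A_k,\nabla h)=0$ by \eqref{absorb}.
\item If $\tau<d_k$, then $\tau<1/k$, and \eqref{cutoff} gives $W_0(A_k)\le C\tau^{-\gamma(M-1)}$. For large $k$, \eqref{absorb} again yields $W_1(A_k,\nabla h)=0$.
\item Otherwise $\chi_k^0<1$. By \eqref{lateral}, this happens on a set of measure at most $C/k$, and there $W_1(A_k,\nabla h)\le C$.
\end{itemize}
Thus $\int_{\O'}W_1(A_k,\nabla h)\to0$. On the other hand, $W_1(0,\nabla h)$ is bounded, and it is at least $1/2$ where $\tau>1/3$. In particular, $J(g)$ is finite. Since $\nabla y_k=\nabla g$ a.e.\ in $\O\setminus\O'$, we arrive at
$$\limsup_{k\to\infty}J(y_k)\le J(g)-\tfrac16|\O'|+\varepsilon\sup_k\|\nabla y_k\|_{L^p}^p\ .$$
The maps $g$ and $y_k$ do not depend on $\varepsilon$. Choosing $\varepsilon$ small finishes the proof.
\end{proof}

\end{document}
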